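\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{MainThm}{Theorem \ref{main}}
\newtheorem*{MainCor}{Corollary \ref{app}}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}\newcommand{\M}{\mathcal M}\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}\newcommand{\W}{\mathcal W}\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\diag}{diag}

\title[Non-vanishing of Miyawaki lifts]{The Non-vanishing of Miyawaki Lifts and the Twisted Standard $L$-function of Siegel Cusp Forms}
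\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\F_{f,g}$ be Ikeda's Miyawaki lift, of degree $2n+r$, of a Siegel eigenform $g$ of degree $r$ with respect to an elliptic eigenform $f$ of weight $2k$. We prove, for all $r\ge1$ and $n\ge0$, that $\F_{f,g}$ is non-zero exactly when $L(k+n,\St(g)\otimes f)$ is non-zero, as predicted by Ikeda. This includes the central case $n=0$. As an application, Ikeda's integral always produces the forms of degree three whose existence Miyawaki conjectured.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The first question about a lifting of automorphic forms defined by an integral is when the integral is non-zero. For theta liftings the answer involves one value of an $L$-function; see \cite{GQT}. We give an answer of this kind for a lifting whose kernel is a cusp form.

Let $k,r\ge1$ and $n\ge0$ be integers such that $\ell=k+n+r$ is even. Let $f\in S_{2k}(SL_2(\Z))$ be a normalized eigenform. Its Ikeda lift $F$ is a Siegel cusp form of degree $2n+2r$ and weight $\ell$ \cite{I1}. For a cuspidal eigenform $g$ of level one, degree $r$ and weight $\ell$, Ikeda \cite{I2} defined the \emph{Miyawaki lift}
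\[
\F_{f,g}(Z)=\int_{Sp_r(\Z)\backslash\mathfrak H_r}F\begin{pmatrix}Z&0\\0&Z'\end{pmatrix}\overline{g^c(Z')}\,(\det\operatorname{Im}Z')^{\ell-r-1}dZ',
\]
where $g^c(Z')=\overline{g(-\overline{Z'})}$. It is a cusp form of degree $2n+r$ and weight $\ell$. Conjecture 5.1 of \cite{I2} expresses its Petersson norm as a non-zero multiple of $L(k+n,\St(g)\otimes f)$, and so predicts when the lift vanishes. This prediction is singled out as an open problem in \cite{At}. We prove it.

\begin{MainThm}
The function $L(s,\St(g)\otimes f)$ is holomorphic at $s=k+n$, and
\[
\F_{f,g}\ne0\iff L(k+n,\St(g)\otimes f)\neq0 .
\]
\end{MainThm}

We make no temperedness assumption on $g$, and we do not use Arthur's classification. We do not prove the exact formula for the norm.

The difficulty is that Ikeda's integral does not unfold to a unique model of $g$. A similar difficulty arises in Segal's integral for $G_2$ \cite{Se}. He pulls back a form coming from a degenerate principal series, removes the small orbits by cuspidality, and arrives at a functional with no uniqueness property. Following the new way of Piatetski-Shapiro and Rallis \cite{PSR}, he disposes of the unramified places by an identity that holds for every functional.

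In our setting, we place $F$ at the bottom of a tower of residual forms $F_0=F,F_1,F_2,\dots$. High in the tower, a Fourier coefficient of the lift of $g$ unfolds to the evaluation of $g$ at a point. At each prime an element of the spherical Hecke algebra acts on this functional, and that element is the unit. Hence some lift in the tower is non-zero. We then lift the first non-zero one back, one step higher, and show that a late first occurrence forces a zero of the $L$-function.

\begin{MainCor}
If $n\ge1$, then $\F_{f,g}\ne0$ whenever $g$ satisfies the Ramanujan conjecture, and for every $g$ when $r\le2$.
\end{MainCor}

The case $(n,r)=(0,1)$ of the theorem is due to Ichino \cite{Ic} and, independently, to Xue (see \cite{At}). Atobe \cite{At} reduced the representation-theoretic form of the problem, for tempered parameters, to the Gan--Gross--Prasad conjecture and a further hypothesis. Ibukiyama, Katsurada and Kojima \cite{IKK} proved a weak form of the norm formula and verified the formula in some cases. Ito \cite{Ito} reformulated it, and Katsurada and Kawamura \cite{KK} proved its case $r=0$.

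Two of our tools are adapted from the theory of theta liftings. One is the tower property of Rallis \cite{Ra}. The other is the use of Eisenstein series to locate a first occurrence, due to M\oe glin \cite{Mo}; see also \cite{GJS}. Residual representations serve as kernels in \cite{Gi}, and a tower for $Sp\times Sp$ on a four-fold cover is studied in \cite{Le}.

\section{Preliminaries}
Put $N=2n+2r$ and $m=2n+r$. Let $\A$ be the adeles of $\Q$ and $\psi$ the standard character of $\Q\backslash\A$. For a group $H$ write $[H]=H(\Q)\backslash H(\A)$.

\subsection{The Groups}
Let $W_b=\Q^{2b}$ be the standard symplectic space, with its standard lattice, and let $G_b=Sp(W_b)$. A partition of the coordinates gives $G_b\times G_c\subset G_{b+c}$. We identify $W_b(\R)$ with $\C^b$ so that the usual maximal compact subgroup is $U(b)$ and holomorphic forms of weight $\ell$ transform by $\det^\ell$. \emph{Level one} means right invariant under $G_b(\widehat\Z)$, a group to which we give volume $1$.

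For an isotropic subspace $X$, let $U_X$ be the unipotent radical of its stabilizer. Let $Q_a\subset G_b$ be the standard parabolic subgroup with Levi factor $GL_a\times G_{b-a}$.

\subsection{Representations and $L$-functions}
Let $\tau$ be the unitary cuspidal representation of $PGL_2(\A)$ generated by $f$. Then $\tau_p=\mu_p\times\mu_p^{-1}$, where $\alpha_p=\mu_p(p)$ has absolute value $1$. The $SO(2)$-weights of $D=\tau_\infty$ are $\pm2k,\pm(2k+2),\dots$.

A cuspidal eigenform of level one, weight $\ell$ and degree $b\le N$ generates an irreducible representation $\eta$ \cite{NPS}. Its real component is the lowest weight module $\D_b$, which is $\det^\ell\otimes\Sym(\Sym^2\C^b)$ as a representation of $U(b)$. The letter $\eta$ always denotes such a representation. All $L$-functions are Euler products over the finite places.

The forms $g$ and $g^c$ have the same Hecke eigenvalues, so from now on we write $g$ for $g^c$. Let $\pi$ and $\Pi$ be generated by $g$ and $F$, and put
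\[
L(s)=L(s,\pi\times\tau)=L(s+k-\tfrac12,\St(g)\otimes f).
\]
We use two results of Ikeda.
\begin{itemize}
\item The Satake parameter of $\Pi_p$ consists of $1$ and $\alpha_p^{\pm1}p^{(N+1)/2-q}$ for $1\le q\le N$ \cite{I1}.
\item If $\F_{f,g}\ne0$, it is an eigenform. Its Satake parameter is that of $\pi_p$ together with $\alpha_p^{\pm1}p^{n+1/2-q}$ for $1\le q\le2n$ \cite[Theorem 1.1]{I2}.
\end{itemize}

\subsection{Some Representations of $U(b)$}
For a partition $\lambda$, let $V^b_\lambda$ be the tensor product of $\det^\ell$ with the dual of the polynomial representation of $U(b)$ of highest weight $\lambda$. Let $\V^b_j$ be the case where $\lambda$ has $j$ parts equal to $2k$. It is realized on the span of the polynomials
\[
(z_1,\dots,z_j)\mapsto\det\big(l_p(z_q)\big)^{2k},\qquad z_q\in\C^b,\quad l_p\in(\C^b)^* .
\]
By the Littlewood--Richardson rule,
\begin{equation}\label{branch}
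\V^{b+c}_j\big|_{U(b)\times U(c)}=\bigoplus_\lambda V^b_\lambda\otimes V^c_{\lambda'},
\end{equation}
where $\lambda$ lies in the $j\times2k$ rectangle and $\lambda'$ is its complement.

\begin{Lem}\label{types}
\begin{enumerate}
\item Up to a scalar there is exactly one non-zero $O(2)^j\times U(b)$-map $\pr:\V_j^{b+2j}\to D^{\otimes j}\otimes\D_b$. For $i\le j$ it factors through $\V_i^{2i}\otimes\V_{j-i}^{b+2j-2i}$ as $\pr\otimes\pr$. For $b=0$, one of its coordinates is evaluation at $(e_1+\sqrt{-1}e_2,\dots,e_{2j-1}+\sqrt{-1}e_{2j})$.
\item The type $V^{b+2}_{(2k+d,d)}$, $d\ge0$, occurs once in $\Ind(D\otimes\D_b)$. The only type $V_\lambda^{b+2}$ with $\lambda_1\le2k$ that occurs there is $\V_1^{b+2}$.
\end{enumerate}
\end{Lem}
\begin{proof}
The $SO(2)$-weights of $V^2_\lambda$ are simple and have absolute value at most $\lambda_1-\lambda_2$. So when one factor $U(2)$ is split off in \eqref{branch}, only $\lambda=(2k,0)$ maps non-trivially to $D$, and it does so in one way. Induction on $j$ gives existence and uniqueness in (1), and uniqueness gives the factorization. The stated evaluation is a non-zero functional of weight $\pm2k$ for each $SO(2)$, so it defines $\pr$ by Frobenius reciprocity.

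A map from $V_\lambda^{b+2}$ to $D\otimes\D_b$ factors through the part on which $U(b)$ acts by $\det^\ell$. That part is $V^2_\lambda$, and (2) follows.
\end{proof}

\subsection{Fourier Coefficients}
Write $W_b=X\oplus W^\circ\oplus X^*$, with $X,X^*$ isotropic and $W^\circ$ orthogonal to both. An element $u\in U_X$ defines $\phi_u\in\Hom(W^\circ,X)$ by $\phi_u(w)=uw-w$. For $\xi\in\Hom(X,W^\circ)$ put
\[
\psi_\xi(u)=\psi(\tr\phi_u\xi),\qquad
\varphi_{X,\xi}(h)=\int_{[U_X]}\varphi(uh)\overline{\psi_\xi(u)}\,du .
\]
For $y\in Sp(W^\circ)$ we have $\psi_\xi(yuy^{-1})=\psi_{y^{-1}\xi}(u)$.

\subsection{The Eisenstein Series}
Let $P\subset G_{b+2j}$ be the standard parabolic subgroup with Levi factor $GL_2^j\times G_b$. No other standard parabolic subgroup is associate to it. For $\mathbf s=(s_j,\dots,s_1)$ consider the normalized induction of
\[
\tau|\det|^{s_j}\otimes\dots\otimes\tau|\det|^{s_1}\otimes\eta .
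\]
The Weyl group consists of the signed permutations. The positive roots are $s_p\pm s_q$ for $p>q$, and $s_p$. The simple ones are $s_{p+1}-s_p$ and $s_1$. The Eisenstein series $E(\phi,\mathbf s)$ has constant term $\sum_wM(w,\mathbf s)\phi$ along $P$. We use the following facts from \cite[I.3, IV.1, IV.3]{MW2}.
\begin{enumerate}
\item[(E1)] The Laurent coefficients of $E(\phi,\mathbf s)$ are concentrated on $P$. A form concentrated on $P$ is determined by its constant term along $P$, and its constant terms along standard parabolic subgroups not containing $P$ vanish. Hence the singularities of $E$ are those of its constant term.
\item[(E2)] For $j=1$, the poles of $M(s)$ with $s>0$ are simple, and the residues are positive semi-definite.
\end{enumerate}

Let $j=1$. By the Gindikin--Karpelevich formula and Lemma \ref{types}, $M(s)$ acts on the level one sections of type $V^{b+2}_{(2k+d,d)}$ by a scalar $c_{b,d}(s)R_\eta(s)$. Here $c_{b,d}$ comes from the real place and
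\[
R_\eta(s)=\frac{L(s,\eta\times\tau)\,\zeta(2s)}{L(s+1,\eta\times\tau)\,\zeta(2s+1)} .
\]
In particular $L(s,\eta\times\tau)$ is meromorphic. The next result is proved in Appendix \ref{appendix}.

\begin{Prop}\label{cinf}
Put $\delta=\ell-k-b-d$. There is a constant $C\ne0$, independent of $d$ and $s$, such that $(-1)^dC\,c_{b,d}(s)$ is finite and positive for real $s>\max(0,|\delta|-\frac12)$.
\end{Prop}

For general $j$, call a section \emph{special} if it has level one and type $\V_j^{b+2j}$.

\begin{Lem}\label{scalar}
On special sections $M(w,\mathbf s)$ is a scalar $c_w(\mathbf s)$. Up to a non-zero constant, it is a product over the positive roots inverted by $w$. The root $s_p$ contributes $c_{b,0}(s_p)R_\eta(s_p)$. The root $s_p\pm s_q$ contributes $c(s_p\pm s_q)$, where $c(s)$ has a simple pole at $s=1$ and is finite and non-zero for $s>1$.
\end{Lem}
\begin{proof}
Factor $M(w,\mathbf s)$ into operators of rank one. Each is a scalar by Lemma \ref{types}(1), which also shows that the operator attached to $G_{b+2}$ is applied to the type $\V_1^{b+2}$.

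Every weight of each $SO(2)$ on $\V_j^{b+2j}$ has absolute value at most $2k$. So the operator attached to $GL_4$ is applied to the $O(4)$-type of highest weight $(2k,2k)$, the minimal type of $\Ind(D\otimes D)$. For $s>0$ this real operator converges, and its image is the Langlands quotient, which contains the minimal type \cite{Vo}. The finite places contribute $L(s,\tau\times\tau)/L(s+1,\tau\times\tau)$.
\end{proof}

\begin{Lem}\label{MS}
Let $I$ be a smooth function of moderate growth on $[G_{b+2j}]$. Assume that its constant term along $P$ transforms under the split centre by a single real normalized exponent $\mathbf s'$. Assume also that the $\tau^{\otimes j}\otimes\eta$-component of this constant term is a special section $\phi\ne0$. Then, for Arthur's truncation $\Lambda^T$ and a constant $C\neq0$,
\[
\int_{[G_{b+2j}]}\Lambda^TE(\phi,\mathbf s)\,\overline I
=C\sum_wc_w(\mathbf s)\frac{e^{\langle w\mathbf s+\mathbf s',T\rangle}}{\prod_{\alpha\text{ simple}}\langle w\mathbf s+\mathbf s',\alpha^\vee\rangle}.
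\]
\end{Lem}
\begin{proof}
This is the computation of \cite[\S4]{Ar}. For very dominant $\mathbf s$, Lemma 4.1 there writes $\Lambda^TE$ as a sum over $P(\Q)\backslash G_{b+2j}(\Q)$ of the sections $\pm M(w,\mathbf s)\phi$, each cut off to a cone with vertex $T$. Unfold this sum. Since the inducing datum is cuspidal, only the stated component of the constant term of $I$ remains. Integrate the exponentials over the cones and continue meromorphically.
\end{proof}

\subsection{A Tower of Kernels}
Let $\tau_i$ be the Speh representation of $GL_{2i}(\A)$. It is the irreducible representation given by the residues at $(\frac{i-1}2,\dots,\frac{1-i}2)$ of the Eisenstein series induced from $\tau^{\otimes i}$ \cite{MW1}. For $u\in\V_i^{2i}$ take the level one section $\kappa\mapsto\pr(\kappa u)$ on $O(2i)$. By Lemma \ref{scalar}, a suitable multiple $\varphi_i^u\in\tau_i$ of the residue has this section as its constant term. Note that $\tau_1=\tau$. Write $\V_j=\V_j^{N+2j}$.

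\begin{Prop}\label{kernels}
For $j\ge0$ there is a non-zero $U(N+2j)$-map $v\mapsto F_j^v$ from $\V_j$ to the level one automorphic forms on $G_{N+2j}$, with image $\C F$ for $j=0$, such that the following hold.
\begin{enumerate}
\item Under $G_{N+2j}(\Q_p)$, the form $F_j^v$ generates a subquotient of the representation induced from the character $\mu_p\circ\det$ of the Siegel parabolic subgroup.
\item The constant term of $F^v_j$ along $Q_a$ vanishes unless $a=2i\le2j$. In that case its restriction to the Levi factor is
\[
(A,z)\mapsto|\det A|^{(N+2j-i+1)/2}\sum_q\varphi_i^{u_q}(A)F_{j-i}^{v_q}(z),
\]
where $\sum u_q\otimes v_q$ is the component of $v$ in $\V_i^{2i}\otimes\V_{j-i}$, for a suitable scaling of this summand of \eqref{branch}.
\end{enumerate}
\end{Prop}
\begin{proof}
Take $\eta=\Pi$. Then
\[
R_\Pi(s)=\frac{L(s,\tau)\,L(s-\frac{N-1}2,\tau\times\tau)\,\zeta(2s)}{L(s+1,\tau)\,L(s+\frac{N+1}2,\tau\times\tau)\,\zeta(2s+1)} .
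\]
By Proposition \ref{cinf} with $\delta=-N/2$, the product $c_{N,0}R_\Pi$ has a simple pole at $\frac{N+1}2$ and is finite and non-zero to the right of it.

Let $\mathbf s^0$ be the point $s_p=\frac{N-1}2+p$. Near it, the factors in Lemma \ref{scalar} have simple poles for the simple roots, and are finite and non-zero for all other roots. Only the longest element inverts every simple root. So the $j$-fold residue of $E$ at $\mathbf s^0$, for the special section $\kappa\mapsto\pr(\kappa v)$, has a single constant term, of exponent $-\mathbf s^0$. Let $F^v_j$ be the multiple whose constant term is that section.

By Langlands' criterion $F_j^v$ is square integrable. It is a spherical Hecke eigenvector, so at $p$ it generates an irreducible representation. The Satake parameter consists of $1$ and $\alpha_p^{\pm1}p^{(N+2j+1)/2-q}$ for $1\le q\le N+2j$. This proves (1).

The vanishing in (2) is (E1). The two functions compared in (2) are concentrated on the same parabolic subgroup of the Levi factor. They have the same constant term there by Lemma \ref{types}(1), so they are equal.
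\end{proof}

\section{The Lifting Integrals}
For $j\ge0$ and $v\in\V_j$ define a function on $[G_{m+2j}]$ by
\[
\M_j^v(x)=\int_{[G_r]}F_j^v(x,y)\overline{g(y)}\,dy .
\]
It has uniform moderate growth. For $j=0$ and $v\ne0$ it is a non-zero multiple of the adelic form of $\F_{f,g}$.

\begin{Thm}\label{main}
The function $L(s)$ is holomorphic at $s=n+\frac12$, and $\F_{f,g}\ne0$ if and only if $L(n+\frac12)\ne0$.
\end{Thm}

We deduce this from two results. The first is proved in Section \ref{sec:unfold}, and the second in Sections \ref{sec:unfold}--\ref{sec:arch}.

\begin{Thm}[Constant Terms]\label{tower}
Let $b+c=N+2j$, and let $\Xi$ be a rapidly decreasing cuspidal function on $[G_c]$. The constant term along $Q_a\subset G_b$ of
\[
x\mapsto\int_{[G_c]}F_j^v(x,y)\overline{\Xi(y)}\,dy
\]
is obtained by replacing $F_j^v$ with its constant term along $Q_a\subset G_{N+2j}$.
\end{Thm}

\begin{Thm}[Occurrence]\label{occur}
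If $j$ is large, then $\M_j^v\ne0$ for some $v$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{main}]
For $p\ge1$ put $\sigma_p=n+p-\frac12$, and let $o_p\in\Z$ be the order of vanishing of $L(s)$ at $\sigma_p$. For large $p$ the Euler product converges, so $o_p=0$.

\emph{Step 1: $o_p\ge o_{p+1}$.} Apply (E2) to $\eta=\pi$ and the types with $d=n$ and $d=n+1$, for which $\delta=0$ and $\delta=-1$. The first type shows that the poles of $R_\pi$ with $s>0$ are simple. For $s>\frac12$ the ratio $c_{r,n+1}(s)/c_{r,n}(s)$ is negative, so semi-definiteness excludes a pole of $R_\pi$. This proves the claim when $\sigma_p>\frac12$. If $\sigma_p=\frac12$, the factor $\zeta(2s)$ already accounts for a simple pole, and the claim follows again.

Thus $o_1\ge0$, and $o_1=0$ if and only if all $o_p$ vanish.

\emph{Step 2: if $o_1=0$, then $\F_{f,g}\ne0$.} By Theorem \ref{occur} there is a least $j$ for which some $\Xi=\M_j^v$ is non-zero. Suppose that $j\ge1$. By Theorem \ref{tower} and Proposition \ref{kernels}(2), the constant terms of $\Xi$ are expressed through the lifts $\M_{j-i}$ with $i\geq1$. Hence $\Xi$ is cuspidal. Having uniform moderate growth, it is rapidly decreasing.

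Choose $u\in\V_1^2$ with $\varphi_1^u\ne0$, and let $v'=u\otimes v\in\V_{j+1}$. Define a function on $[G_{r+2}]$ by
\[
I(y')=\int_{[G_{m+2j}]}F_{j+1}^{v'}(x,y')\overline{\Xi(x)}\,dx .
\]
By the same two results, its constant term along $Q_2$, restricted to $GL_2\times G_r$, is
\[
|\det A|^{N/2+j+1}\varphi_1^u(A)\int_{[G_{m+2j}]}F_j^v(x,y)\overline{\Xi(x)}\,dx .
\]
The normalized exponent is $\frac N2+j+1-(r+\frac32)=\sigma_j$, and the same holds for the $U(r+2)$-translates of $I$. The pairing of the last integral with $g$ is $\|\Xi\|^2$. So the $\tau\otimes\pi$-component $\phi$ of the constant term is non-zero. By \eqref{branch}, its types are $V^{r+2}_\lambda$ with $\lambda_1\le2k$. Hence $\phi$ is special, by Lemma \ref{types}(2).

Put $c_\pi=c_{r,0}R_\pi$. Lemma \ref{MS} gives
\[
\int\Lambda^TE(\phi,s)\,\overline I=C\left(\frac{e^{(\sigma_j+s)T}}{\sigma_j+s}+c_\pi(s)\frac{e^{(\sigma_j-s)T}}{\sigma_j-s}\right).
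\]
By Proposition \ref{cinf} with $\delta=n$, and because $o_j=o_{j+1}=0$, the function $c_\pi$ does not vanish at $\sigma_j$. Let $d\in\{0,1\}$ be the order of its pole there. The right side has a pole of order $d+1$ at $\sigma_j$. By (E1) the left side has a pole of order at most $d$. This contradiction shows that $j=0$.

\emph{Step 3: if $\F_{f,g}\ne0$, then $o_1=0$.} Let $\Sigma$ be the representation generated by $\F_{f,g}$. By Ikeda's theorem,
\[
R_\Sigma(s)=\frac{L(s)}{L(s+1)}\cdot\frac{L(s-n+\frac12,\tau\times\tau)\,\zeta(2s)}{L(s+n+\frac12,\tau\times\tau)\,\zeta(2s+1)} .
\]
The second factor has a simple pole at $\sigma_1$, also when $n=0$. It is finite and non-zero at $\sigma_p$ for $p\ge2$. By Proposition \ref{cinf} with $\delta=-n$, the function $c_{m,0}$ is finite and non-zero at every $\sigma_p$.

Choose $j\ge1$ with $o_{j+1}=0$. With $u$ as above, let $v=u^{\otimes j}\otimes1\in\V_j$. The group $U(r)$ acts on $v$ by $\det^\ell$, so $v$ lies in the summand $\V_j^{m+2j}\otimes\det^\ell$ of \eqref{branch}. Apply Theorem \ref{tower} and Proposition \ref{kernels}(2) $j$ times. The constant term of $I=\M_j^v$ along $P$ is a non-zero special section for $\eta=\Sigma$. Its normalized exponent on the $p$-th factor $GL_2$ is
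\[
\tfrac N2+p-(m+2p-\tfrac12)=-\sigma_p .
\]

Put $\boldsymbol\sigma=(\sigma_j,\dots,\sigma_1)$, and restrict Lemma \ref{MS} to a generic line through $\boldsymbol\sigma$. The term $w=1$ has a pole of order $j$. The other terms cannot cancel it for all $T$, since their Laurent coefficients are polynomials in $T$ times $e^{\langle w\boldsymbol\sigma-\boldsymbol\sigma,T\rangle}$, and $w\boldsymbol\sigma\neq\boldsymbol\sigma$. By (E1), some $c_w$ therefore has a pole of order at least $j$ on the line.

By Step 1, only the simple roots can contribute poles to $c_w$, and each contributes at most a simple pole. So $w$ inverts all simple roots and is the longest element. The order of the pole of $c_w$ is then
\[
j-\sum_{p=1}^j(o_p-o_{p+1})=j-o_1 .
\]
Hence $o_1=0$.
\end{proof}

\section{$U_X$-Orbits of Lagrangian Subspaces}

\begin{Prop}\label{small}
Let $\varphi=F_j^v$, let $W_{N+2j}=X\oplus W^\circ\oplus X^*$, and let $\xi\in\Hom(X,W^\circ)$ have image $Z$.
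\begin{enumerate}
\item If $Z$ is not isotropic, then $\varphi_{X,\xi}=0$.
\item If $Z$ is isotropic, then $\varphi_{X,\xi}$ is left invariant under $U_Z(\A)$, where $U_Z\subset Sp(W^\circ)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Fix a prime $p$. The induced representation in Proposition \ref{kernels}(1) is the space of sections of a line bundle on the variety of Lagrangian subspaces over $\Q_p$. Let $J$ be its module of $(U_X,\psi_\xi)$-coinvariants.

Stratify the variety by the dimension of the intersection with $X$. Each stratum is fibred by $U_X$-orbits, with representatives
\[
\fl=X_0\oplus\fl^\circ\oplus X_0' .
\]
Here $X_0\subset X$, its annihilator in $X^*$ is $X_0'$, and $\fl^\circ$ is a Lagrangian subspace of $W^\circ$. If $\phi\in\Hom(W^\circ,X)$ vanishes on $\fl^\circ$, its adjoint takes values in $\fl^\circ$. Hence $\phi=\phi_u$ for some $u$ fixing $\fl$. So the orbit of $\fl$ supports the character $\psi_\xi$ only if $Z\subset\fl^\circ$. By localization \cite{BZ}, $J=0$ in case (1).

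In case (2), suppose that $Z\subset\fl^\circ$. Then $U_Z$ fixes $\fl$ and $\psi_\xi$. Being unipotent, it acts trivially on the fibre at $\fl$ and preserves the measure on the orbit. So it acts trivially on the coinvariants of each orbit, and hence on those of each stratum. Thus $U_Z(\Q_p)$ acts unipotently on $J$. It is a union of compact groups, so it acts trivially.

Both conclusions pass to subquotients. This proves (1), and shows in case (2) that $\varphi_{X,\xi}$ is left invariant under $U_Z(\Q_p)$. It is also invariant under $U_Z(\Q)$, and $U_Z(\Q)U_Z(\Q_p)$ is dense in $U_Z(\A)$.
\end{proof}

\section{Unfolding}\label{sec:unfold}
Let $b+c=N+2j$, let $X\subset W_b$ be isotropic, and let $\xi'\in\Hom(X,W^\circ\cap W_b)$. The quotient of $U_X$ by $U_X\cap G_b$ is the vector group $\Hom(W_c,X)$. Fourier expansion along it shows that the $(X,\xi')$-coefficient of $x\mapsto F_j^v(x,y)$ is
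\begin{equation}\label{expand}
\sum_{\xi\in\Hom(X,W_c)}(F_j^v)_{X,\xi'+\xi}(x,y).
\end{equation}
Since $F_j^v$ has uniform moderate growth, the sum of the absolute values has moderate growth in $y$. This justifies the unfoldings below.

\begin{proof}[Proof of Theorem \ref{tower}]
Take $\xi'=0$. The term $\xi=0$ gives the asserted expression. Group the other terms by $Z=\xi(X)$, which is isotropic by Proposition \ref{small}(1). The sum of the terms with a given $Z$ is invariant under the rational stabilizer of $Z$ in $G_c$. By Proposition \ref{small}(2) it is also invariant under the adelic unipotent radical of that stabilizer. After unfolding the sum over the $Z$ of a given dimension, the integral against $\overline\Xi$ contains a constant term of $\Xi$. So it vanishes.
\end{proof}

We turn to Theorem \ref{occur}. Put $a=2r$ and assume $j\ge a$. Write
\[
W_{m+2j}=W_a\oplus W_r'\oplus W_{N+2j-2a},\qquad W_a=X\oplus X^*,
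\]
where $W_r'$ is a second copy of $W_r$. Complex conjugation gives a map $w\mapsto\bar w$ from $W_r$ to $W_r'$. It negates the symplectic form and preserves the lattices and the metrics. So $\Delta=\{(\bar w,w)\}$ is isotropic, and $Y=X\oplus\Delta$ is a Lagrangian subspace of $W_{2a}=W_a\oplus W_r'\oplus W_r$.

Fix an isomorphism $\xi'':X\to W_r$ that matches the lattices. Put $\xi'=\overline{\xi''}$ and $\xi_0=\xi'+\xi''$, so that $\xi_0(X)=\Delta$. For $\varphi\in\tau_a$ put
\[
\W(\varphi)=\int_{[M_a]}\varphi\begin{pmatrix}1&t\\0&1\end{pmatrix}\overline{\psi(\tr t)}\,dt ,
\]
where $M_a$ is the space of $a\times a$ matrices. We use a lattice basis of $X$ and its image under $\xi_0$ to identify $GL(Y)$ with $GL_{2a}$.

\begin{Prop}\label{unfold}
We have
\begin{equation}\label{unfolded}
(\M_j^v)_{X,\xi'}(x)=\int_{G_r(\A)}(F_j^v)_{X,\xi_0}(x,y)\overline{g(y)}\,dy .
\end{equation}
The coefficient $(F_j^v)_{X,\xi_0}$ is obtained by taking the constant term along $U_Y$ and then applying $\W$ on $GL(Y)$.
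\end{Prop}
\begin{proof}
In \eqref{expand}, the image of $\xi'+\xi$ is isotropic exactly when $\xi=\gamma\xi''$ for some $\gamma\in G_r(\Q)$, and $\gamma$ is then unique. The corresponding term is $(F_j^v)_{X,\xi_0}(x,\gamma^{-1}y)$. This gives \eqref{unfolded}.

By Proposition \ref{small}(2) we may add an integration over $[U_\Delta]$. The group $U_XU_\Delta$ is the unipotent radical of the stabilizer of the flag $X\subset Y$. The resulting character is trivial on $U_Y$ and equals $\psi(\tr t)$ on the quotient.
\end{proof}

\section{Unramified Computation}
The form $g$ enters \eqref{unfolded} through evaluation at a point, a functional with no local invariance. The next proposition needs none.

\begin{Prop}\label{unram}
Let $e_0$ be a spherical vector in a smooth representation of $G_{N+2j}(\Q_p)$, and let $\mathcal L$ be a $(U_X,\psi_{\xi_0})$-equivariant functional on that representation. Let $v_0\in\pi_p$ be spherical. For \textbf{every} linear functional $\mathcal L'$ on $\pi_p$,
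\[
\int_{G_r(\Q_p)}\mathcal L(ye_0)\overline{\mathcal L'(yv_0)}\,dy=\mathcal L(e_0)\overline{\mathcal L'(v_0)} .
\]
\end{Prop}
\begin{proof}
For $u\in U_X(\Z_p)$ we have $\mathcal L(ye_0)=\psi_{y^{-1}\xi_0}(u)\mathcal L(ye_0)$. So $\mathcal L(ye_0)\ne0$ forces $y^{-1}\xi''$ to be integral, which means $y\in G_r(\Z_p)$. Thus $y\mapsto\mathcal L(ye_0)$ is $\mathcal L(e_0)$ times the unit of the spherical Hecke algebra.
\end{proof}

Applying this at one prime after another, we obtain, for real $x$,
\begin{equation}\label{real}
(\M_j^v)_{X,\xi'}(x)=\int_{G_r(\R)}(F_j^v)_{X,\xi_0}(x,y)\overline{g(y)}\,dy .
\end{equation}

We also need the following standard fact; compare \cite{CFGK}.

\begin{Lem}\label{spehp}
The $(M_a,\psi\circ\tr)$-equivariant functionals on $\tau_{a,p}$ form a line. A generator is invariant under the diagonal $GL_a(\Q_p)$ and is non-zero on the spherical vector.
\end{Lem}
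\begin{proof}
The representation $\tau_{a,p}$ is induced from $(\mu_p\circ\det)\otimes(\mu_p^{-1}\circ\det)$ on $GL_a\times GL_a$. Only the open Bruhat cell supports the character, so the functional is the Jacquet integral. The diagonal $GL_a$ acts on it by $\mu_p\mu_p^{-1}=1$. Its value on the spherical vector is $\prod_{q=1}^a(1-\alpha_p^2p^{-q})\ne0$.
\end{proof}

\section{Archimedean Computation}\label{sec:arch}

\begin{Lem}\label{speh}
If $\varphi\in\tau_a$ is a non-zero smooth vector of level one, then $\W(\diag(A,1)\varphi)\neq0$ for some $A\in GL_a(\R)$.
\end{Lem}
\begin{proof}
By Lemma \ref{spehp}, $\W=\W_\infty\otimes\W_{\rm fin}$, where $\W_{\rm fin}$ is non-zero on the spherical vector. Moreover $\W$ is invariant under the diagonal $GL_a(\Q)GL_a(\A_{\rm fin})$, and so by density under the diagonal $GL_a(\R)$. Let $R$ be the parabolic subgroup of type $(a,a)$. If the lemma fails, then $\W_\infty(h\varphi_\infty)=0$ for all $h\in R(\R)$.

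At the prime $2$, convolve the spherical vector along $M_a(\Q_2)$ with the function whose Fourier transform is the indicator of $GL_a(\Z_2)$. This does not change the value of the local functional. So we obtain a form $\varphi'\ne0$ with the same real component.

Consider $\varphi'$ at the points whose components at $\infty$ and $2$ lie in $R$. Its degenerate Fourier coefficients along $M_a$ vanish there because of the prime $2$. The non-degenerate ones vanish because of the real place. By weak approximation these points are dense in $[GL_{2a}]$. Hence $\varphi'=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{occur}]
Let $l_1,\dots,l_a$ be the complex coordinates on $W_{2a}(\R)$ that belong to $W_a(\R)$. Put $u=\det(l_p(z_q))^{2k}\in\V_a^{2a}$. The group $U(r)\subset G_r(\R)$ acts on $u$ by $\det^\ell$. Choose $v'\in\V_{j-a}$ and a real point $z$ with $F_{j-a}^{v'}(z)\neq0$, and take $v=u\otimes v'$.

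Let $\gamma\in G_{2a}(\Z)$ carry the standard Lagrangian subspace, with its basis, to $Y$. For $h\in G_{2a}(\R)$ write $\gamma^{-1}h=p\kappa$, where $\kappa\in U(2a)$ and $p$ lies in the Siegel parabolic subgroup with Levi part $B$. Put
\[
\Phi(h)=\W(B\varphi_a^{\kappa u}).
\]
This function is continuous, has moderate growth, and does not depend on $j$. Let $\|h\|$ be the factor by which $h^{-1}$ multiplies Euclidean volume on $Y(\R)$. It is a constant multiple of $|\det B|^{-1}$. Propositions \ref{kernels}(2) and \ref{unfold} give
\begin{equation}\label{explicit}
(F_j^v)_{X,\xi_0}(h,z)=C_j\,\Phi(h)\,\|h\|^{-e},\qquad e=\tfrac12(N+2j-a+1),\quad C_j\ne0 .
\end{equation}

Write $\gamma^{-1}=p_1\kappa_1$. If $h$ stabilizes $Y$ and acts on it by a matrix $B$, then $\Phi(h)=\W(B\varphi')$, where $\varphi'$ is a fixed real translate of $\varphi_a^{\kappa_1u}$. We claim that $\varphi'\ne0$. Let $(x_q)$ and $(d_q)$ be orthonormal bases of $X(\R)$ and $\Delta(\R)$. Then $u$ takes the value $1$ at $(x_q+\sqrt{-1}d_q)_q$. The element $\kappa_1$ carries these two bases to an orthonormal basis of the standard Lagrangian subspace. By Lemma \ref{types}(1), $\pr(\kappa\kappa_1u)\neq0$ for some $\kappa\in O(2a)$. So $\varphi_a^{\kappa_1u}$ has a non-zero constant term, which proves the claim.

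Choose $y_0\in G_r(\R)$ with $g(y_0)\neq0$. Let $\bar y_0\in Sp(W_r')(\R)$ be its conjugate, so that $(\bar y_0,y_0)$ preserves $\Delta$. By Lemma \ref{speh} there is $A\in GL(X)(\R)$ such that $h_0=(A,\bar y_0,y_0)$ satisfies $\Phi(h_0)\ne0$. These choices do not depend on $j$. Since $h_0$ stabilizes $Y$, equations \eqref{real} and \eqref{explicit} show that $(\M_j^v)_{X,\xi'}(A,\bar y_0,z)$ is a non-zero multiple of
\begin{equation}\label{laplace}
\int_{G_r(\R)}\Phi(h_0y)\overline{g(y_0y)}\,\|y\|^{-e}dy .
\end{equation}

If $y$ has singular values $\exp(\pm t_q)$, then $\|y\|=\prod_q\cosh t_q$. So as $e\to\infty$, the measure $\|y\|^{-e}dy$, scaled to have mass $1$, concentrates on $U(r)$. This remains true when it is tested against continuous functions of moderate growth. The function $\Phi(h_0y)\overline{g(y_0y)}$ is right $U(r)$-invariant. Hence the scaled integral \eqref{laplace} tends to $\Phi(h_0)\overline{g(y_0)}\neq0$ as $j\to\infty$.
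\end{proof}

\section{Application: Lifts That Never Vanish}

\begin{Cor}\label{app}
If $n\ge1$, then $\F_{f,g}\ne0$ whenever $g$ satisfies the Ramanujan conjecture, and for every $g$ when $r\le2$.
\end{Cor}
\begin{proof}
Under the Ramanujan conjecture the Euler product of $L(s)$ converges absolutely at $n+\frac12\ge\frac32$, so Theorem \ref{main} applies. This covers $r=1$ by Deligne's theorem. By \cite{We} it covers $r=2$, unless $g$ is the Saito--Kurokawa lift of some $\tau'$. In that case
\[
L(n+\tfrac12)=L(n+\tfrac12,\tau)\,L(n,\tau'\times\tau)\,L(n+1,\tau'\times\tau),
\]
and Rankin--Selberg $L$-functions do not vanish for $s\ge1$.
\end{proof}

Take $n=r=1$. For all eigenforms $f\in S_{2\ell-4}(SL_2(\Z))$ and $g\in S_\ell(SL_2(\Z))$, the integral $\F_{f,g}$ is then a non-zero eigenform of degree $3$ and weight $\ell$. Its standard $L$-function is
\[
L(s,g,\St)\,L(s+\ell-2,f)\,L(s+\ell-3,f).
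\]
These are the forms predicted by Miyawaki \cite{Mi}. Their existence was known from Arthur's multiplicity formula (see \cite{At}), which does not show that Ikeda's integral produces them.

\appendix
\section{Computing $c_{b,d}(s)$}\label{appendix}
Put $\nu=\ell-b$, $\delta=\nu-k-d$ and $t_{1,2}=s\pm(k-\frac12)$. We write $\doteq$ for equality up to a non-zero constant that does not depend on $d$ or on the complex variable. We prove that
\begin{equation}\label{formula}
c_{b,d}(s)\doteq\frac{\Gamma(t_1+\nu)\Gamma(t_2+\nu)}{\Gamma(t_1+\ell)\Gamma(t_2+\ell)}\cdot\frac{(-1)^d\,4^{-s}\,\Gamma(2s)}{(s+k-\frac12)\,\Gamma(s+\frac12+\delta)\,\Gamma(s+\frac12-\delta)} .
\end{equation}
Since $t_2+\nu=s+\frac12+\delta+d$, all the arguments are positive in the range of Proposition \ref{cinf}. So \eqref{formula} implies that proposition.

\subsection{Reduction to $Sp_4(\R)$}
First consider $\Ind(|\cdot|^t\otimes\D_b)$ on $G_{b+1}(\R)$. Realize $\D_b$ as the module generated by $J^{-\ell}$, where $J$ is the scalar automorphy factor at the base point. The section of type $\det^\ell$ is
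\[
\Phi_t(h)=J(h)^{-\ell}\,|h^{-1}e_1|^{-2\gamma(t)},\qquad\gamma(t)=\tfrac12(t+1-\nu).
\]
It lies in the principal series with exponents $(t,\ell-b,\dots,\ell-1)$. The intertwining operator multiplies it by a product of rank one factors:
\begin{multline*}
\frac{2^{-t}\Gamma(t)}{\Gamma(\frac{t+1+\ell}2)\Gamma(\frac{t+1-\ell}2)}\prod_{q=1}^b\prod_\pm\frac{\Gamma\big(\frac{t\pm(\ell-q)}2\big)}{\Gamma\big(\frac{t\pm(\ell-q)+1}2\big)}\\
\doteq\frac{\Gamma(t+\nu)}{\Gamma(t+\ell)}\cdot\frac{2^{-t}\Gamma(t)}{\Gamma(\frac{t+1+\nu}2)\Gamma(\frac{t+1-\nu}2)} .
\end{multline*}
Here we telescoped the two products and used the duplication formula.

A long root vector $\mathsf X\in\mathfrak p^-$ kills $J^{-\ell}$. Suitably scaled, it satisfies $\mathsf X|h^{-1}e_1|^2=\zeta^2$ and $\mathsf X\zeta=0$, where $\zeta$ is a complex-valued linear function of $h^{-1}e_1$. Hence
\[
\mathsf X^q\Phi_t=(-1)^q\,(\gamma(t))_q\,\big(\zeta/|h^{-1}e_1|\big)^{2q}\,\Phi_t ,
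\]
where $(\gamma)_q$ is the rising factorial. The intertwining operator commutes with $\mathsf X$. So its eigenvalue on $V^{b+1}_{(2q)}$ is its eigenvalue on $\det^\ell$ times $(\gamma(-t))_q/(\gamma(t))_q$, and this ratio depends on $(b,\ell)$ only through $\nu$.

Therefore the eigenvalues for $(b,\ell)$ are those for $(0,\nu)$ multiplied by $\Gamma(t+\nu)/\Gamma(t+\ell)$ and by a constant independent of $q$. For $(0,\nu)$ the inducing character carries the sign $\operatorname{sgn}^\nu$.

Now embed $D|\det|^s$ in $|\cdot|^{t_1}\times|\cdot|^{t_2}$. Then $M(s)$ is the restriction of a product of three operators: the one above at $t_2$, a $GL_2$ operator, and the one above at $t_1$. On the type $V^{b+2}_{(2k+d,d)}$, all three act through the subspace on which $U(b)$ acts by $\det^\ell$. This subspace is a representation of $U(2)$ that is independent of $b$ up to a power of $\det$. The outer two operators are diagonal in its weight basis, with the eigenvalues just found. The middle one depends only on the action of $SO(2)$.

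So $c_{b,d}(s)$ is, in the sense of $\doteq$, the first fraction in \eqref{formula} times a scalar $c^\circ(s)$. This scalar is the eigenvalue of the intertwining operator of $\Ind(D|\det|^s)$, on $G_2(\R)=Sp_4(\R)$, at the $U(2)$-type of highest weight $(\delta+k,\delta-k)$.

\subsection{The Integral on $Sp_4(\R)$}
Realize this type on the forms of degree $2k$ on $\C^2$, with $(\kappa v)(z)=(\det\kappa)^{\delta+k}v(\kappa^{-1}z)$. Let $\epsilon=(1,\sqrt{-1})/\sqrt2$. The corresponding section is
\[
\phi_v(\kappa)=(\kappa v)(\epsilon)\,\mathbf e\pm(\kappa v)(\bar\epsilon)\,\mathbf e',
\]
where $\mathbf e,\mathbf e'$ are unit vectors of extreme weight in the two halves of $D$. For $\det A>0$ the operator $D(A)$ preserves these halves, and
\[
\langle D(A)\mathbf e,\mathbf e\rangle=(\det A)^k\langle A\epsilon,\epsilon\rangle^{-2k}.
\]
By the Bruhat decomposition, the intertwining integral at the identity is a constant multiple of
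\[
\int_{U(2)}|\det S|^{s-3/2}\,D(S)\,\phi_v(\kappa^{-1})\,d\kappa,\qquad S=\operatorname{Im}\kappa .
\]
The integrand is right $O(2)$-invariant, so we may restrict to $\det S>0$. Take $v(z)=\langle z,\epsilon\rangle^{2k}$ and pair with $\mathbf e$. We get
\[
c^\circ(s)\doteq\int_{\det S>0}(\det S)^{s+k-3/2}\left(\frac{\langle\kappa\epsilon,\epsilon\rangle}{\langle S\epsilon,\epsilon\rangle}\right)^{2k}(\det\kappa)^{-\delta-k}\,d\kappa .
\]

In the basis $\epsilon,\bar\epsilon$ write $\kappa=e^{\sqrt{-1}\theta}\left(\begin{smallmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{smallmatrix}\right)$. Then
\[
\langle\kappa\epsilon,\epsilon\rangle=e^{\sqrt{-1}\theta}\alpha,\qquad\langle S\epsilon,\epsilon\rangle=\alpha\sin\theta,\qquad\det S=\sin^2\theta-|\beta|^2 .
\]
The variable $|\beta|^2$ is uniformly distributed on $[0,1]$. Integrating it out gives
\begin{align*}
c^\circ(s)&\doteq\frac1{s+k-\frac12}\int_0^\pi(\sin\theta)^{2s-1}e^{-2\sqrt{-1}\delta\theta}\,d\theta\\
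&=\frac{(-1)^\delta\,\pi\,2^{1-2s}\,\Gamma(2s)}{(s+k-\frac12)\,\Gamma(s+\frac12+\delta)\,\Gamma(s+\frac12-\delta)} .
\end{align*}
This proves \eqref{formula}. \qed

\end{document}
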